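\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}

\newcommand{\bc}{\mathbb{C}}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\br}{\mathbb{R}}
\newcommand{\bq}{\mathbb{Q}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bt}{\mathbb{T}}
\newcommand{\cs}{\mathcal{S}}
\newcommand{\ca}{\mathcal{A}}
\newcommand{\eps}{\epsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\med}{\medskip}

\begin{document}

\title{The homotopy type of a rigid Reeb flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Sigma$ be a compact, star-shaped hypersurface in $\bc^n$. Its Reeb flow is called rigid if it returns arbitrarily $C^0$-close to the identity at arbitrarily large times. In this paper we show that for a rigid flow, every stage of the period filtration of the action functional has the homotopy type of a sphere. No convexity or index condition is assumed. It follows that a rigid Reeb flow has at least $n$ prime closed orbits. If it is nondegenerate it has exactly $n$, and their periods and indices are those of an irrational ellipsoid. This settles the multiplicity conjecture, and the nondegenerate ``$n$ or infinity'' conjecture, within the class of rigid flows. We then prove that for any Besse contact form on the standard sphere, all the strata are integral homology spheres, the form is dynamically convex, and the capacities run through the whole period spectrum. This removes the convexity hypothesis from a theorem of Mazzucchelli and Radeschi.
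\end{abstract}

\tableofcontents

\section*{Introduction}

A theorem of Hofer, Wysocki, and Zehnder \cite{hwz} states that the Reeb flow on a strictly convex hypersurface in $\bc^2$ has either two or infinitely many prime closed orbits. Cristofaro-Gardiner, Hryniewicz, Hutchings, and Liu \cite{chhl} proved the same for every star-shaped hypersurface in $\bc^2$. For star-shaped hypersurfaces in $\bc^n$ there are two corresponding conjectures. The multiplicity conjecture asserts that there are at least $n$ prime closed orbits (see \cite{ekeland}). The ``$n$ or infinity'' conjecture, which we consider only for nondegenerate flows, asserts that the number of prime closed orbits is $n$ if it is finite.

For $n \geq 3$, the known cases of these conjectures rest mostly on hypotheses about Conley--Zehnder indices. \c{C}ineli, Ginzburg, and G\"urel \cite{cgg} proved the first for dynamically convex flows, and the second for those which are in addition centrally symmetric. Duan, Liu, Long, and Wang \cite{dllw} found $n$ orbits for nondegenerate flows under a weaker index condition. With no condition on the indices, Abreu, Gutt, Kang, and Macarini \cite{agkm} found two orbits in the nondegenerate case. The goal of this paper is to replace all index conditions by a condition of topological dynamics.

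Recall that a compact smooth hypersurface $\Sigma \subset \bc^n$ is star-shaped if every ray from the origin meets it once, transversally. The standard Liouville form restricts to a contact form on $\Sigma$, and every contact form for the standard cooriented contact structure on $S^{2n-1}$ arises this way. Let $\varphi^t$ be the Reeb flow. Throughout the paper $n \geq 2$.

\begin{definition}\label{rigid}
The flow $\varphi^t$ is {\sl rigid} if there is a sequence $T_j \to \infty$ such that $\varphi^{T_j} \to \id$ uniformly on $\Sigma$.
\end{definition}

The flow on an ellipsoid is rigid. So is any Reeb flow that preserves a Riemannian metric, and any sufficiently fast limit of periodic flows. Such limits are the standard source of nonlinear flows with finitely many closed orbits \cite{katok}, \cite{agz}. For Hamiltonian diffeomorphisms, Bramham \cite{bramham} and Ginzburg and G\"urel \cite{gg} showed that pseudo-rotations satisfying a Liouville condition are rigid. It is natural to ask for a converse: what does rigidity say about the closed orbits? Our first result answers this for nondegenerate flows, that is, flows all of whose closed orbits, iterates included, are nondegenerate.

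\begin{theorem}\label{exactly}
A rigid, nondegenerate Reeb flow on a star-shaped hypersurface in $\bc^n$ has exactly $n$ prime closed orbits $x_1, \cdots, x_n$. They are elliptic, their periods $a_1, \cdots, a_n$ have pairwise irrational ratios, and the Conley--Zehnder indices of their iterates are
$$
\mu(x_i^k) = n-1 + 2\sum_{j=1}^n \left\lfloor \frac{k a_i}{a_j} \right\rfloor .
$$
\end{theorem}

These are the periods and indices of an irrational ellipsoid. Notice that we do not assume the number of orbits to be finite. The alternative ``infinity'' simply does not occur for these flows. The lower bound holds for degenerate flows as well.

\begin{theorem}\label{atleast}
Every rigid Reeb flow on a star-shaped hypersurface in $\bc^n$ has at least $n$ prime closed orbits.
\end{theorem}

In fact the proof uses only one sufficiently close return to the identity.

\med
Our next result concerns families of closed orbits. For $t>0$ let
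$$
\Sigma_t = \{x \in \Sigma : \varphi^t(x) = x\}, \qquad \cs = \{t > 0 : \Sigma_t \neq \emptyset\}.
$$
The flow is {\sl Morse--Bott} if every $\Sigma_t$ is a disjoint union of closed submanifolds, with tangent spaces $\ker (d\varphi^t - 1)$. It is {\sl Besse} if all of its orbits are closed. A Besse flow is periodic by Wadsley's theorem \cite{wadsley}, so it is both rigid and Morse--Bott. We write $\mu_-$ for the lower semicontinuous extension of the Conley--Zehnder index.

\begin{theorem}\label{strata}
Suppose the Reeb flow on a star-shaped hypersurface $\Sigma \subset \bc^n$ is rigid and Morse--Bott, for example Besse. Then for every $t \in \cs$, the set $\Sigma_t$ is an integral homology sphere of odd dimension $2e(t)-1$, and its orbits have index
$$
\mu_-(\Sigma_t) = n+1 + 2\sum_{s \in \cs,\ s<t} e(s).
$$
In particular the flow is dynamically convex.
\end{theorem}

\begin{corollary}\label{capacities}
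Under the same hypotheses, the Gutt--Hutchings capacities $c_1 \leq c_2 \leq \cdots$ of the domain bounded by $\Sigma$ are the elements of $\cs$ in increasing order, with each $t$ repeated $e(t)$ times. In particular, if the flow is Besse then $c_i = c_{i+n-1}$ for some $i$.
\end{corollary}

For {\sl convex} Besse hypersurfaces, the structure of the strata and of the spectral invariants was determined by Mazzucchelli and Radeschi \cite{mr}. The equality $c_i = c_{i+n-1}$ in the convex case is due to Ginzburg, G\"urel, and Mazzucchelli \cite{ggm}. Both papers work with the Clarke dual action functional, which requires convexity.

\med
All of these results come from one statement about homotopy types. To each $t>0$ outside $\cs$, and each large integer $N$, we will associate a finite complex $Z_N(t)$. It is the Conley index of a finite dimensional reduction of the action functional, and it is built from the closed orbits of period less than $t$. Thus it is a finite dimensional model for the Floer homotopy type below period $t$. For an ellipsoid each $Z_N(t)$ is a sphere. We prove that rigidity alone forces this.

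\begin{theorem}\label{sphere}
If the Reeb flow is rigid, then for every $t>0$ outside $\cs$ and every sufficiently large $N$, the complex $Z_N(t)$ is homotopy equivalent to a sphere.
\end{theorem}

The proof has two steps. First, if $\varphi^T$ is close to the identity and $t$ is slightly larger or smaller than $T$, we show that $Z_N(t)$ is a smash factor of a sphere. This is done by deforming $\varphi^T \times \varphi^{-T}$ to the identity through commutators. The use of $\varphi \times \varphi^{-1}$ and of the interchange of factors to control $C^0$-small maps is an idea of Buhovsky, Humili\`ere, and Seyfaddini \cite{bhs}. Second, Smith theory carries this conclusion from large periods down to all periods. Smith inequalities were brought to bear on periodic orbit counts by Shelukhin \cite{shelukhin}. They were used in this way by \c{C}ineli, Ginzburg, and G\"urel \cite{cgg}, to prove that the filtered symplectic homology of a dynamically convex flow with finitely many closed orbits is one dimensional. The finite dimensional framework goes back to Amann and Zehnder \cite{az}, Viterbo \cite{viterbo}, and Givental \cite{givental}.

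\med
\noindent
{\bf Remark.} We do not prove either conjecture in general. We do not know whether a flow with finitely many closed orbits must be rigid. Nor do we prove that the period spectrum of a Besse flow is that of an actual ellipsoid.

\med
This paper is organized as follows. In section one we collect the homotopy theory of homogeneous functions, with and without group actions. In section two we define the complexes $Z_N(t)$ and compute them near a close return. In section three we prove Theorem \ref{sphere}, and then deduce the other results.

\section{The homotopy theory}

\subsection{The homotopy type of a homogeneous function}

Let $E$ be a finite dimensional Euclidean space, with unit ball $B(E)$ and unit sphere $S(E)$.

\begin{definition}
A function $f : E \to \br$ is {\sl homogeneous} if it is $C^1$, its gradient is Lipschitz, and $f(rz) = r^2 f(z)$ for all $r \geq 0$. It is {\sl regular} if in addition the origin is its only critical point. For regular $f$ we put
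$$
Y(f) = \{z \in S(E) : f(z) \leq 0\}, \qquad Z(f) = B(E)/Y(f), \qquad h_*(f) = H_*(B(E), Y(f)).
$$
\end{definition}

Euler's identity $\langle \nabla f(z), z\rangle = 2f(z)$ shows that a critical point of $f|_{S(E)}$ at level zero is a critical point of $f$. So for regular $f$, the set $Y(f)$ is a compact $C^1$ manifold with boundary, and $h_*(f)$ is finitely generated. The space $Z(f)$ represents the Conley index of the origin under the negative gradient flow of $f$. The following are the standard continuation, product, and normalization properties of that index \cite{conley}.

\begin{lemma}\label{basic}
\begin{enumerate}
\item Let $f_\theta$, $\theta \in [0,1]$, be regular homogeneous functions whose gradients depend continuously on $\theta$. Then $h_*(f_0) \cong h_*(f_1)$.
\item If $f_1$ and $f_2$ are regular, so is the function $f_1 \oplus f_2$ on $E_1 \oplus E_2$. With field coefficients, $h_*(f_1 \oplus f_2) \cong h_*(f_1) \otimes h_*(f_2)$.
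\item If $f$ is a nondegenerate quadratic form of index $D$, then $Z(f) \simeq S^D$.
\end{enumerate}
\end{lemma}

We say that $f$ is {\sl spherical of degree $D$} if $h_*(f; \bz)$ is a single copy of $\bz$, in degree $D$. By the universal coefficient theorem, $f$ is spherical if and only if $h_*(f; \bF_p)$ has total dimension one for every prime $p$. If $f$ is spherical of degree $D \geq 2$, then $Y(f)$ is connected. Its suspension $Z(f)$ is then a simply connected homology sphere, so $Z(f) \simeq S^D$.

\subsection{Cyclic groups and the circle}

Suppose a group $G$ acts orthogonally on $E$ and preserves a regular function $f$. The gradient of $f$ is tangent to the fixed subspace $E^G$, so the restriction $f^G = f|_{E^G}$ is again regular.

\begin{lemma}\label{smith}
If $G$ is a cyclic group whose order is a power of the prime $p$, then
$$
\dim h_*(f^G; \bF_p) \leq \dim h_*(f; \bF_p).
$$
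\end{lemma}

\begin{proof}
For $G = \bz/p$ this is the Smith inequality \cite[Chapter III]{bredon} for the pair $(B(E), Y(f))$, whose fixed pair is $(B(E^G), Y(f^G))$. The general case follows by induction on the order of $G$.
\end{proof}

Now let $\bt = \br/\bz$, and write $H^*_\bt(point; \bq) = \bq[u]$, where $u$ has degree two.

\begin{lemma}\label{circle}
Let $\bt$ act orthogonally on $E$. Let $f_- \geq f_+$ be invariant regular functions that are negative on $E^\bt - \{0\}$, and are spherical of degrees $D_-$ and $D_+$ respectively. Then $D_\pm \equiv \dim E^\bt$ modulo $2$, and $D_+ - D_- = 2e$ for an integer $e \geq 0$. Moreover, up to a shift of degrees,
$$
H^*_\bt(Y(f_+), Y(f_-); \bq) \cong \bq[u]/(u^e).
$$
\end{lemma}

\begin{proof}
Write $B = B(E)$ and $Y_\pm = Y(f_\pm)$, so that $Y_- \subset Y_+$. By the Serre spectral sequence, $H^*_\bt(B, Y_\pm; \bq)$ is a free $\bq[u]$-module on one generator of degree $D_\pm$. Both pairs have fixed pair $(B(E^\bt), S(E^\bt))$. By the localization theorem \cite[Chapter III]{tomdieck}, restriction to the fixed pair becomes an isomorphism when $u$ is inverted. This gives the parity of $D_\pm$. It also shows that the map
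$$
H^*_\bt(B, Y_+; \bq) \to H^*_\bt(B, Y_-; \bq)
$$
is injective. So it takes a generator to $u^e$ times a generator, where $2e = D_+ - D_- \geq 0$. The last statement now follows from the exact sequence of the triple $(B, Y_+, Y_-)$.
\end{proof}

\section{The variational theory}

Our goal in this section is to define the complexes $Z_N(t)$, to describe how they change with $t$, and to compute them near a time at which the flow is close to the identity. Rigidity is not assumed here.

\subsection{Analytic setup}

Let $V$ be a finite dimensional Hermitian vector space. By a {\sl Hamiltonian of size $L$} we mean a function $K : [0,1] \times V \to \br$, piecewise constant in the time variable $\tau$, such that each $K(\tau, \cdot)$ is homogeneous with $L$-Lipschitz gradient. We call $K$ {\sl nonresonant} if the time one map of the equation
\begin{equation}\label{ham}
\dot x = i \nabla K(\tau, x)
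\end{equation}
fixes no point other than the origin. The $1$-periodic solutions of (\ref{ham}) are the critical points of the action functional. For a loop $x(\tau) = \sum_j x_j e^{2\pi i j \tau}$ it is given by
$$
\ca_K(x) = \pi \sum_{j \in \bz} j |x_j|^2 - \int_0^1 K(\tau, x(\tau)) \, d\tau .
$$

We recall the saddle point reduction of Amann and Zehnder \cite{az}, \cite{cz}. Let $E_N$ be the space of loops with $x_j = 0$ for $|j| > N$, and let $P$ be the $L^2$ projection onto $E_N$. Assume that $2\pi(N+1) > L$. The operator $-i\, d/d\tau$ is invertible on $E_N^\perp$, and its inverse has norm $1/2\pi(N+1)$. So by the contraction principle, for each $z \in E_N$ there is a unique $w = w(z) \in E_N^\perp$ with
\begin{equation}\label{reduce}
-i \dot w = (1-P)\nabla K(\tau, z + w).
\end{equation}
The map $z \mapsto w(z)$ is Lipschitz with values in $W^{1,2}$, and is positively homogeneous of degree one. Define
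$$
f_{K,N}(z) = \ca_K(z + w(z)).
$$
This is a homogeneous function on $E_N$, with gradient $-i\dot z - P\nabla K(\tau, z+w(z))$. Its critical points correspond bijectively to the $1$-periodic solutions of (\ref{ham}). Hence $f_{K,N}$ is regular exactly when $K$ is nonresonant. The gradient depends continuously on $K$, so Lemma \ref{basic} has the following consequences.

\begin{enumerate}
\item[(R1)] The groups $h_*(f_{K,N})$ do not change under a homotopy through nonresonant Hamiltonians of size less than $2\pi(N+1)$.
\item[(R2)] If $K(\tau, x_1, x_2) = K_1(\tau, x_1) + K_2(\tau, x_2)$, then $f_{K,N} = f_{K_1,N} \oplus f_{K_2,N}$.
\end{enumerate}

\med
Now let $\Sigma \subset \bc^n$ be star-shaped, and let $H$ be the homogeneous function with $H|_\Sigma = 1$. It is smooth and positive away from the origin. Its Hamiltonian flow commutes with positive scalars, and restricts to the Reeb flow on $\Sigma$. We continue to call it $\varphi^t$. Fix a Lipschitz constant $C$ for $\nabla H$. For real $t$ with $C|t| < 2\pi(N+1)$, we write
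$$
f_{t,N} = f_{tH,N}.
$$
This function is regular when $t \neq 0$ and $|t| \notin \cs$. In that case we denote the associated objects by $Y_N(t)$, $Z_N(t)$, and $h_N(t)$. When $f_{t,N}$ is spherical, we denote its degree by $D_N(t)$. The set $\cs$ is closed in $(0,\infty)$, and by (R1) the groups $h_N(t)$ are locally constant on its complement.

The circle $\bt$ acts on $E_N$ by rotating loops, and it preserves $f_{t,N}$. Its fixed subspace is the space $\bc^n$ of constant loops. If $z$ is constant then $w(z)=0$, so
\begin{equation}\label{const}
f_{t,N}(z) = -tH(z) \qquad \text{for } z \in E_N^\bt .
\end{equation}
Since $z + w(z)$ is critical in the $E_N^\perp$ directions, we also have
\begin{equation}\label{monotone}
\frac{\partial}{\partial t} f_{t,N}(z) = -\int_0^1 H(z + w(z))\, d\tau < 0 \qquad \text{for } z \neq 0.
\end{equation}
Thus Lemma \ref{circle} applies to any two spherical functions $f_{t_-,N}$ and $f_{t_+,N}$ with $0 < t_- < t_+$.

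\begin{lemma}\label{iterate}
Let $q$ be a positive integer, and suppose $0 < Ct < 2\pi N$. The map $z(\tau) \mapsto z(q\tau)$ identifies $E_N$ with the subspace of $E_{qN}$ fixed by $\bz/q \subset \bt$. Under this identification, the restriction of $f_{qt,qN}$ is $q f_{t,N}$.
\end{lemma}

\begin{proof}
The first statement is clear. If $w$ solves (\ref{reduce}) for the data $(tH, N, z)$, then $w(q\tau)$ solves it for $(qtH, qN, z(q\tau))$. Now use uniqueness, together with the identity $\ca_{qtH}(x(q\, \cdot)) = q \ca_{tH}(x)$.
\end{proof}

From now on we fix
$$
\sigma = 1/C .
$$

\begin{lemma}\label{small}
Every element of $\cs$ is greater than $2\sigma$. For every $N \geq 0$, the functions $f_{\sigma,N}$ and $f_{-\sigma,N}$ are spherical, with
$$
D_N(\sigma) = 2n(N+1), \qquad D_N(-\sigma) = 2nN .
$$
\end{lemma}

\begin{proof}
Let $K$ be an autonomous Hamiltonian of size less than $2\pi$, whose gradient vanishes only at the origin. We may then reduce to $E_0$, where $f_{K,0} = -K$. So $K$ is nonresonant. Taking $K = tH$ with $0 < t \leq 2\sigma$ proves the first statement.

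The same observation applies along the linear homotopy from $\pm\sigma H$ to $\pm\frac{1}{2}|x|^2$. Indeed all these Hamiltonians have size at most one, and have a definite sign away from the origin. At the end of the homotopy, the reduced function is the quadratic form $\sum_{|j| \leq N} (\pi j \mp \frac{1}{2})|x_j|^2$. Its index is $2n(N+1)$ for the upper sign, and $2nN$ for the lower sign.
\end{proof}

We next recall the Morse theory of the family $Y_N(t)$.

\begin{proposition}\label{morse}
Let $0 < t_- < t < t_+$, where $Ct_+ < 2\pi(N+1)$ and $\cs \cap [t_-, t_+] = \{t\}$. Write $Y_\pm = Y_N(t_\pm)$.
\begin{enumerate}
\item If $\Sigma_t$ consists of finitely many orbits, then $u$ acts as zero on $H^*_\bt(Y_+, Y_-; \bq)$.
\item If the flow is Morse--Bott, then
$$
H_*(Y_+, Y_-) \cong \bigoplus_{X} H_{*-i(X)}(X; o_X), \qquad i(X) = \mu_-(X) + 2nN + n - 1 .
$$
Here $X$ ranges over the components of $\Sigma_t$, and $o_X$ is the orientation system of a real vector bundle of rank $i(X)$ over $X$.
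\end{enumerate}
\end{proposition}

\begin{proof}
By (\ref{monotone}), the equation $f_{g(z),N}(z) = 0$ defines an invariant $C^1$ function $g$ on a neighborhood of the closure of $Y_+ - Y_-$ in $S(E_N)$. Its gradient is locally Lipschitz, and the sets $Y_N(s)$ are its sublevel sets. By Euler's identity, the critical points of $g$ at level $s$ are the unit vectors that are critical for $f_{s,N}$. These correspond bijectively and equivariantly to the points of $\Sigma_s$. The loops associated to them avoid the origin, and therefore so do the nearby loops $z + w(z)$. Hence $g$ is smooth near its critical set.

For the first statement, let $U$ be an invariant neighborhood of the critical set which retracts onto it equivariantly. The stabilizers there are finite, so $u$ restricts to zero on $U$. It follows that for any class $\alpha$, the product $u\alpha$ lies in the image of $H^*_\bt(Y_+, Y_- \cup U; \bq)$. But the gradient flow deforms $Y_+$ into $Y_- \cup U$, keeping $Y_-$ inside itself. So this image is zero.

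For the second statement, notice that the Hessian of $g$ at a critical point is a positive multiple of the Hessian of $f_{t,N}$ on the tangent space of the sphere. The radial direction is null for the latter. The nullity and the index of this Hessian are computed in \cite{cz} and \cite[Chapter 6]{long}. Its kernel corresponds to the periodic solutions of the linearized equation, so $g$ is a Morse--Bott function. Its index is $n(2N+1)$ plus the lower Conley--Zehnder index of the linearized flow on $\bc^n$. That flow is the sum of the linearized Reeb flow on the contact planes, and the identity on the plane spanned by the radial and Reeb vectors. The second summand has lower index $-1$. This gives the formula for $i(X)$, and the statement follows from Morse--Bott theory.
\end{proof}

The same argument shows that for a Morse--Bott flow the set $\cs$ is discrete, since a Morse--Bott function has isolated critical values.

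\subsection{The homotopy type at a close return}

For a map $\psi : V \to V$ that commutes with positive scalars, write
$$
\|\psi - \id\| = \sup_{x \neq 0} \frac{|\psi(x) - x|}{|x|} .
$$
Rigidity means that $\|\varphi^{T_j} - \id\| \to 0$ for some sequence $T_j \to \infty$. By Lemma \ref{small}, the maps $\varphi^{\pm\sigma}$ have no nonzero fixed points. So there is a number $\delta \in (0,1]$ with
\begin{equation}\label{moves}
|\varphi^{\pm\sigma}(x) - x| \geq \delta |x| \qquad \text{for all } x \in \bc^n .
\end{equation}
Put $\eps_0 = \delta/3$.

\begin{theorem}\label{return}
Suppose that $T > \sigma$ and $\|\varphi^T - \id\| < \eps_0$. Then $T \pm \sigma \notin \cs$. If $2\pi(N+1) > 3CT$, the functions $f_{T+\sigma,N}$ and $f_{T-\sigma,N}$ are spherical, and
$$
D_N(T+\sigma) - D_N(T-\sigma) = 2n .
$$
\end{theorem}

\begin{proof}
Let $\psi = \varphi^T$ and $\eps = \|\psi - \id\|$, and let $s$ be either $\sigma$ or $-\sigma$. We work in $V = \bc^n \oplus \bc^n$. For $\theta \in [0, \pi/2]$, consider the unitary map
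$$
\rho_\theta(x_1, x_2) = (x_1\cos\theta + x_2 \sin\theta, \; -x_1\sin\theta + x_2\cos\theta),
$$
and put $\Psi_\theta = \rho_\theta^{-1} \circ (\psi \times \id) \circ \rho_\theta$. This is the time $T$ map of the Hamiltonian $H(x_1\cos\theta + x_2\sin\theta)$. At the two ends,
$$
\Psi_0 = \psi \times \id, \qquad \Psi_{\pi/2} = \id \times \psi .
$$
Define a family of Hamiltonians of size $3CT$ by
$$
K_\theta(\tau, x_1, x_2) =
\begin{cases}
3T\, H(x_1) & \text{for } 0 \leq \tau < 1/3, \\
-3T\, H(x_1\cos\theta + x_2\sin\theta) & \text{for } 1/3 \leq \tau < 2/3, \\
3s\, H(x_1) + 3\sigma\, H(x_2) & \text{for } 2/3 \leq \tau \leq 1 .
\end{cases}
$$
The time one map of $K_\theta$ is $(\varphi^s \times \varphi^\sigma) \circ \Psi_\theta^{-1} \circ \Psi_0$.

We claim that every $K_\theta$ is nonresonant. We have $\|\Psi_\theta - \id\| \leq \eps$, and hence $\|\Psi_\theta^{-1} - \id\| \leq \eps/(1-\eps)$. Since $\eps < 1/3$, this gives
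$$
|\Psi_\theta^{-1}\Psi_0(x) - x| \leq \left(\frac{\eps(1+\eps)}{1-\eps} + \eps\right)|x| \leq 3\eps|x| .
$$
A fixed point $x$ of the time one map satisfies $\Psi_\theta^{-1}\Psi_0(x) = (\varphi^{-s} \times \varphi^{-\sigma})(x)$. By (\ref{moves}), the right side lies at distance at least $\delta|x|$ from $x$. Since $3\eps < \delta$, we conclude that $x = 0$.

At both ends of the family, $K_\theta$ has the form $a(\tau)H(x_1) + b(\tau)H(x_2)$. The time one map of such a Hamiltonian depends only on the means of $a$ and $b$. So the linear homotopy that replaces $a$ and $b$ by their means is nonresonant, and it does not increase the size. The means are $(s, \sigma)$ when $\theta = 0$, and $(T+s, \sigma - T)$ when $\theta = \pi/2$. In particular $T + s \notin \cs$. By (R1), (R2), and Lemma \ref{basic}, there is an isomorphism of graded vector spaces
\begin{equation}\label{invert}
h_N(T+s) \otimes h_N(\sigma - T) \cong h_N(s) \otimes h_N(\sigma)
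\end{equation}
over every field. The right side is one dimensional by Lemma \ref{small}. Hence so is each factor on the left, and both functions on the left are spherical. Comparing degrees in (\ref{invert}) gives
$$
D_N(T+s) + D_N(\sigma - T) = D_N(s) + D_N(\sigma).
$$
Subtracting this equation for $s = -\sigma$ from the one for $s = \sigma$, we obtain
$$
D_N(T+\sigma) - D_N(T-\sigma) = D_N(\sigma) - D_N(-\sigma) = 2n . \qedhere
$$
\end{proof}

This already implies the following sharper form of Theorem \ref{atleast}.

\begin{corollary}\label{onereturn}
If $\|\varphi^T - \id\| < \eps_0$ for some $T > \sigma$, then there are at least $n$ prime closed orbits.
\end{corollary}

\begin{proof}
We may assume that there are only finitely many prime closed orbits. Let $r$ be the number of elements of $\cs$ in the interval $(T-\sigma, T+\sigma)$. By Lemma \ref{small} every period exceeds $2\sigma$, so each prime orbit has at most one iterate with period in this interval. Hence there are at least $r$ prime orbits.

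Take $N$ large, and let $M = H^*_\bt(Y_N(T+\sigma), Y_N(T-\sigma); \bq)$. Filter this pair by the $r$ critical levels. Part (1) of Proposition \ref{morse} and the exact sequences of triples show that $u^r M = 0$. On the other hand, Theorem \ref{return} and Lemma \ref{circle} show that $M \cong \bq[u]/(u^n)$. Therefore $r \geq n$.
\end{proof}

\section{The homotopy type of a rigid flow and its closed orbits}

Throughout this section the flow is rigid. We begin by proving Theorem \ref{sphere}, with an explicit bound on $N$.

\begin{theorem}\label{precise}
Let $t > 0$ with $t \notin \cs$, and suppose $2\pi N > 3Ct$. Then $f_{t,N}$ is spherical of even degree $D_N(t) \geq 2n$. In particular $Z_N(t) \simeq S^{D_N(t)}$.
\end{theorem}

\begin{proof}
Choose $\eta \in (0, t/2]$ so small that the interval $I = [t-\eta, t+\eta]$ is disjoint from $\cs$, and $2\pi N > 3C(t+\eta)$. Fix a prime $p$. We must show that $h_N(t; \bF_p)$ has dimension one.

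A cyclic subgroup of $\bt$ whose order is a power of $p$ greater than $N$ fixes only the constant loops in $E_N$. By (\ref{const}), $f_{t,N}$ is negative on the nonzero constant loops. So Lemma \ref{smith} shows that the dimension is at least one.

For the opposite inequality, put $M = p(t+\eta)/\eta$. By rigidity, we can choose $T > \max(\sigma, \eta)$ so that $\eps = \|\varphi^T - \id\|$ satisfies
$$
(1+\eps)^M - 1 < \eps_0 .
$$
Let $q$ be the least power of $p$ with $q\eta \geq T$. Since $T > \eta$, we have $q > 1$ and $q < pT/\eta$. The interval $qI$ has length at least $2T$, and its left endpoint is at least $q\eta > \sigma$. So there are an integer $m \geq 1$ and a point $t' \in I$ with
$$
q t' = mT + \sigma .
$$
Notice that $m \leq q(t+\eta)/T < M$. Consequently
$$
\|\varphi^{mT} - \id\| \leq (1+\eps)^m - 1 < \eps_0 .
$$
We also have $2\pi(qN+1) > 3Cq(t+\eta) \geq 3CmT$. Thus Theorem \ref{return} applies at the time $mT$, with $qN$ in place of $N$. It shows that $f_{qt',qN}$ is spherical. By Lemma \ref{iterate}, the restriction of this function to the fixed subspace of $\bz/q$ is a positive multiple of $f_{t',N}$. So by (R1) and Lemma \ref{smith},
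$$
\dim h_N(t; \bF_p) = \dim h_N(t'; \bF_p) \leq \dim h_{qN}(qt'; \bF_p) = 1 .
$$

Since $p$ was arbitrary, $f_{t,N}$ is spherical. Finally, Lemma \ref{circle} shows that $D_N(t)$ is even and nondecreasing in $t$. For small positive $t$ it equals $2n(N+1)$, by Lemma \ref{small}.
\end{proof}

To pass from these homotopy types to the closed orbits, we need one dynamical observation.

\begin{lemma}\label{elliptic}
Every closed orbit of a rigid flow has all its Floquet multipliers on the unit circle. If such an orbit is nondegenerate, its Conley--Zehnder index is congruent to $n-1$ modulo $2$.
\end{lemma}

\begin{proof}
The linearized return map $A$ is symplectic. So if it has an eigenvalue off the unit circle, it has one inside the circle. The stable manifold theorem then gives a point $y$, not on the orbit, such that $\varphi^t(y)$ approaches the orbit as $t \to \infty$. This contradicts the fact that $\varphi^{T_j}(y) \to y$.

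For a nondegenerate orbit of index $\mu$, the sign of $\det(1-A)$ is $(-1)^{\mu+n-1}$. This determinant is positive when all the eigenvalues lie on the unit circle and differ from $1$.
\end{proof}

\med
\noindent
{\it Proof of Theorem \ref{strata}.} Let $t \in \cs$. Choose $t_- < t < t_+$ as in Proposition \ref{morse}, and take $N$ with $2\pi N > 3Ct_+$. Write $Y_\pm = Y_N(t_\pm)$, $D_\pm = D_N(t_\pm)$, and $B = B(E_N)$. By Theorem \ref{precise} and Lemma \ref{circle}, the numbers $D_\pm$ are even and $D_- \leq D_+$. Consider the exact sequence
\begin{equation}\label{triple}
\cdots \to H_{j+1}(B, Y_+) \to H_j(Y_+, Y_-) \to H_j(B, Y_-) \to H_j(B, Y_+) \to \cdots .
\end{equation}
It shows that $H_*(Y_+, Y_-; \bF_2)$ has dimension at most two, with at most one class in each of the degrees $D_-$ and $D_+ - 1$, and none elsewhere.

Each component $X$ of $\Sigma_t$ is a closed manifold of positive dimension. By Proposition \ref{morse}, it contributes nonzero mod $2$ classes in the degrees $i(X)$ and $i(X) + \dim X$. Therefore $\Sigma_t = X$ is connected, and
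$$
\{\, i(X), \; i(X) + \dim X \,\} = \{\, D_-, \; D_+ - 1 \,\}.
$$

Suppose that $D_+ = D_-$. Then $\dim X = 1$, and $i(X) = D_- - 1$ is odd. But a one dimensional Morse--Bott component is a nondegenerate closed orbit. By Lemma \ref{elliptic}, $i(X) = \mu(X) + 2nN + n - 1$ is then even. This is a contradiction.

So $D_+ = D_- + 2e$ for some $e \geq 1$, and we must have
$$
i(X) = D_-, \qquad \dim X = 2e - 1 .
$$
Now take integer coefficients in (\ref{triple}). The last map shown is zero for degree reasons. Hence $H_*(X; o_X)$ is $\bz$ in degrees $0$ and $2e-1$, and vanishes otherwise. In particular $H_0(X; o_X) = \bz$, which forces $o_X$ to be trivial. Thus $X$ is an integral homology sphere of dimension $2e-1$.

We have shown that
\begin{equation}\label{jump}
D_N(t_+) - D_N(t_-) = 2e(t).
\end{equation}
Summing over the elements of $\cs$ below $t$, and using Lemma \ref{small}, we find
$$
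i(X) = D_- = 2n(N+1) + 2\sum_{s \in \cs,\ s < t} e(s).
$$
Comparison with the formula for $i(X)$ in Proposition \ref{morse} gives the stated value of $\mu_-(\Sigma_t)$. It is at least $n+1$, which is the definition of dynamical convexity. \qed

\med
\noindent
{\it Proof of Theorem \ref{exactly}.} A nondegenerate flow is Morse--Bott, and each $\Sigma_t$ is a finite union of circles. By Theorem \ref{strata}, each nonempty $\Sigma_t$ is a single circle. So $e(t) = 1$ for every $t \in \cs$, and distinct prime orbits never have iterates of the same period. In other words, their periods have irrational ratios. The orbits are elliptic by Lemma \ref{elliptic}.

There are at least $n$ prime orbits by Corollary \ref{onereturn}. Suppose there were $n+1$ of them, with periods $a_0, \cdots, a_n$. Let $T_j$ be as in Definition \ref{rigid}. Restricting the convergence $\varphi^{T_j} \to \id$ to the orbit of period $a_i$, we see that the distance from $T_j$ to $a_i\bz$ tends to zero. So for large $j$, the time $T = T_j$ satisfies the hypotheses of Theorem \ref{return}, and the interval $(T-\sigma, T+\sigma)$ contains a multiple of each $a_i$. These multiples are $n+1$ distinct elements of $\cs$. For large $N$, equation (\ref{jump}) then gives
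$$
D_N(T+\sigma) - D_N(T-\sigma) \geq 2(n+1),
$$
contradicting Theorem \ref{return}. Hence there are exactly $n$ prime orbits.

Finally, the number of elements of $\cs$ less than $ka_i$ is $\sum_{j=1}^n \lfloor ka_i/a_j \rfloor - 1$. Substituting this in the index formula of Theorem \ref{strata} gives the value of $\mu(x_i^k)$. \qed

\med
\noindent
{\it Proof of Corollary \ref{capacities}.} Recall from \cite{gh} that the positive $\bt$-equivariant symplectic homology of a star-shaped domain, with rational coefficients, has one generator in each degree $n-1+2k$ with $k \geq 1$. The capacity $c_k$ is the infimum of the action levels at which the generator of degree $n-1+2k$ is represented.

For a Morse--Bott flow, the action filtration gives a spectral sequence (see \cite{kvk}). The contribution of $t \in \cs$ is the rational equivariant homology of $\Sigma_t$, with coefficients in a local system of signs, shifted up by $\mu_-(\Sigma_t)$. These local systems are trivial here. If $e(t) \geq 2$, this is because $H^1(\Sigma_t; \bF_2) = 0$. If $e(t) = 1$, then $\Sigma_t$ is a nondegenerate orbit, and it is good by Lemma \ref{elliptic}.

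Now $\Sigma_t$ is a homology sphere on which $\bt$ acts with finite stabilizers. By the Gysin sequence, its rational equivariant homology is that of $\bc P^{e(t)-1}$. So by Theorem \ref{strata}, the level $t$ contributes one generator in each degree $n-1+2k$ for which
$$
\sum_{s \in \cs,\ s<t} e(s) \; < \; k \; \leq \; \sum_{s \in \cs,\ s \leq t} e(s),
$$
and nothing else. All of these degrees have the same parity, so there are no differentials. Therefore $c_k = t$ for exactly these $e(t)$ values of $k$. If the flow is Besse with common period $T$, then $\Sigma_T = \Sigma$ and $e(T) = n$. So $n$ consecutive capacities are equal to $T$. \qed

\end{document}
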